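\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sech}{\operatorname{sech}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\begin{document}
\title{Unbounded multiplicity for supercritical semilinear elliptic equations in all smooth simply connected planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Dirichlet problem for $-\Delta u=\la f(u)$ in the plane with supercritical growth, such as $e^{u^p}$ with $p>2$ or a multiple exponential. In a disc, the bifurcation curve is known to oscillate around a singular solution, which produces arbitrarily many solutions. We prove that there are arbitrarily many solutions in \emph{every} smooth bounded simply connected domain. No symmetry, convexity, genericity or nondegeneracy is assumed. More precisely, every unbounded branch has a singular value $\la^*>0$ such that either there are infinitely many solutions at $\la^*$, or there are at least $|\la-\la^*|^{-\kappa}$ solutions, with $\kappa>0$, on intervals accumulating at $\la^*$. Intersection numbers are replaced by a Sard type estimate for the energy, and several simultaneous blow-up points are handled by Diophantine approximation.
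\end{abstract}

\tableofcontents

\section{Introduction}
We are concerned with the number of solutions of
\begin{equation}\label{p}
\begin{cases}
-\Delta u=\la f(u),\ u>0&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega.
\end{cases}
\end{equation}
Throughout, $\Omega\subset\R^2$ is a bounded simply connected domain with smooth boundary, $\la>0$, and $f$ grows faster than the Trudinger--Moser nonlinearity $e^{u^2}$.

The model for this subject is the theorem of Joseph--Lundgren \cite{JL}. For $f(u)=e^u$ in a ball of dimension $3\le N\le9$, the solution curve oscillates around the value $\la^*$ of a singular solution. Hence there are infinitely many solutions at $\la^*$, and arbitrarily many nearby. It is natural to ask how much of this is due to the growth of $f$ and how much to the symmetry of the ball. In nonradial domains, Dancer \cite{Da} and Figalli--Zhang \cite{FZ} obtained infinitely many turning or bifurcation points from the divergence of the Morse index. This does not yield large multiplicity, because the successive folds of a curve need not overlap.

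In dimension two, the radial theory is now well developed. Naimen \cite{N1,N2} described large solutions in a disc as infinite towers of bubbles, quantifying the bouncing process of \cite{MM}. He deduced the oscillation of the bifurcation curve whenever a singular solution with suitable asymptotics exists, for instance one constructed in \cite{FIRT}. Kumagai \cite{K1} obtained infinitely many turning points, and Kikuchi--Kumagai \cite{KK} proved the oscillation for a general class of nonlinearities. Most recently, Kumagai \cite{K3} proved the uniqueness of the radial singular solution and the convergence of the curve to it.

Two works go beyond the disc. Kumagai \cite{K2} found infinitely many turning or bifurcation points in strictly convex domains when $f$ is at least doubly exponential. Del Pino--Guerra--Musso \cite{DGM} constructed towers of $k$ bubbles for $ue^{u^{2+\e}}$ in domains with two symmetry axes, with $\e$ small depending on $k$. Neither result gives unbounded multiplicity for a fixed nonlinearity.

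In this paper we prove unbounded multiplicity in every domain $\Omega$ as above. The main difficulty is that nothing is known about the linearized operator at a singular solution. The singular solutions may be degenerate, may form continua, and may have several singular points. Our argument allows all of these possibilities.

\subsection{Setting with generalized exponential growth}
Put $g=\log f$ and $F(u)=\int_0^uf$. We always assume the following.
\begin{enumerate}
\item[(F0)] $f\in C^1([0,\infty))$ and $\inf_{u>0}f(u)/u>0$.
\item[(F1)] $g'(u)>0$ and $g''(u)>0$ for large $u$, and
\[
\lim_{u\to\infty}\frac{g'(u)^2}{g(u)g''(u)}=q\in[1,2).
\]
\item[(F2)] $f$ is real analytic on $(0,\infty)$, and there are $c,C>0$ with two properties. First, $f$ has a bounded holomorphic extension to $\{0<|\zeta|<c,\ |\arg\zeta|<c\}$. Second, for large $u$, $g$ extends holomorphically to $\{|\zeta-u|<cg(u)/g'(u)\}$, with $|g(\zeta)|\le Cg(u)$ there.
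\end{enumerate}
Condition (F1) is the supercriticality condition of \cite{N1,N2}. Conditions (F1) and (F2) hold at infinity for the examples of those papers,
\[
u^me^{u^p+cu^{\bar p}},\quad e^{u^p(\log u)^l}\quad(p>2,\ \bar p<p),\qquad
\exp_k(u^m(\log u)^l)\quad(k\ge2,\ m>0),
\]
where $\exp_k$ is the $k$-fold exponential. For the last example, note that by Cauchy's estimate the second property in (F2) passes from a function to its exponential.

\subsection{Outline of the oscillation analysis}
A large solution has boundedly many peaks. Near each peak it is almost radial, and it oscillates about a radial singular solution $V$. We record this oscillation by a vector $z\in\R^2$. As the height of the peak tends to infinity, $z$ approaches $0$ along a spiral whose angle is a negative power of $|z|$, up to slowly varying factors. Thus the spiral makes many turns inside a thin annulus. This feature is absent from the logarithmic spiral of \cite{JL}.

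Away from the peaks the problem is variational. For fixed $\la$, the renormalized outer energy $S$ satisfies $dS=|z|^2d\theta$ up to a small error, where $\theta=\arg z$. Hence a closed family of outer solutions with fixed $\la$ and bounded complexity cannot wind around a thin annulus. By analyticity, the complexity is bounded, and the structure of these families changes at only boundedly many values of $\la$. The branch does wind, so it must return to one of these values again and again. With several peaks, the contributions of different peaks to $dS$ might cancel. We exclude this by simultaneous Diophantine approximation and the monotone dependence of the angle on the amplitude.

Several tools are borrowed. The change of variable through $\int_u^\infty1/f$ is used in \cite{FIRT}. Radial singular solutions, and the weakly damped oscillator near them, are studied in \cite{FIRT,KK,K3}; we rederive what we need in the presence of a nonradial error. The selection of a closest pair of peaks is Schoen's method, see \cite{LZ}. The conformal Pohozaev identity is used as in \cite{Ba}, and the symmetrization of the Green kernel as in \cite{SS}. Our estimate for almost critical values is in the spirit of Yomdin \cite{Y}. The use of simultaneous approximation is inspired by Lochak's proof of Nekhoroshev's theorem \cite{Lo}.

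\subsection{Organization}
Section \ref{s:main} states the results, and Section \ref{s:pre} contains preliminaries. Sections \ref{s:con} and \ref{s:osc} describe a solution near a peak. Section \ref{s:red} reduces the outer problem to finitely many analytic functions. Section \ref{s:proof} contains the counting argument, which is the main new point.

The letters $c,C$ denote positive constants that do not depend on the solution. We pass to subsequences without relabelling.

\section{Main results: Unbounded multiplicity}\label{s:main}
Let $\mathcal S\subset(0,\infty)\times C^1(\bar\Omega)$ be the set of classical solutions $(\la,u)$ of \eqref{p}. An \emph{unbounded branch} is a connected component of $\mathcal S$ on which $\|u\|_\infty$ is unbounded. One always exists, by Lemma \ref{l:branch}.

We call $(\la,U)$ a \emph{singular solution} if $U$ solves \eqref{p} classically outside a nonempty finite subset of $\Omega$ and tends to infinity at each point of this subset.

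\begin{theorem}\label{t:main}
Let $\Omega\subset\R^2$ be any smooth bounded simply connected domain. Assume (F0), (F1) and (F2), and let $\mathcal C$ be any unbounded branch. Then there are a singular solution $(\la^*,U^*)$ with $\la^*>0$, intervals $I_n$ of positive length converging to $\{\la^*\}$, and integers $N_n\to\infty$ with the following property. For every $\la\in I_n$, the branch $\mathcal C$ contains at least $N_n$ solutions of \eqref{p}, and their maxima tend to infinity uniformly as $n\to\infty$. Moreover, at least one of the following holds.
\begin{enumerate}
\item[(i)] For $\la=\la^*$, the branch $\mathcal C$ contains infinitely many solutions, with unbounded maxima.
\item[(ii)] There is $\kappa>0$ such that $N_n\ge|\la-\la^*|^{-\kappa}$ for all $n$ and all $\la\in I_n$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:main}
Let $f(u)$ be $e^{u^p}$ or $ue^{u^p}$ with $p>2$, or $\exp_k(u)$ with $k\ge2$. For every smooth bounded simply connected planar domain and every $N\in\mathbb N$, there is a nonempty open interval of values $\la$ for which \eqref{p} has at least $N$ solutions.
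\end{corollary}

The condition $q<2$ cannot be dropped from the theorem. For $e^{u^p}$ with $1\le p\le2$ in a disc, $\la\to0$ as $\|u\|_\infty\to\infty$; see \cite[Remark 1.4]{K3}.

\begin{remark}
We do not prove that (i) always holds, as it does in a disc. The variational structure alone cannot give this. Consider the function
\[
S(\la,A,y)=y^3/3+(A^2-\la)y+Ay^3
\]
near the origin, and the planar set $\{(A,S_A):S_y=0\}$. For $\la\le0$ this set is empty or consists of the origin. For $\la>0$ it is a small figure eight, one lobe of which surrounds the origin. A spiral tending to the origin eventually misses this set for each fixed $\la$. We do not know whether such a degeneracy occurs for \eqref{p}.
\end{remark}

\section{Preliminaries}\label{s:pre}
\subsection{Properties of the nonlinearity}
Put $\sigma=1/q\in(1/2,1]$. For large $s$, define $h(s)$, $b(s)$ and $\beta(s)$ by
\[
\int_{h(s)}^\infty\frac{du}{f(u)}=\frac12e^{-2s},\qquad b=-\frac{h''}{h'},\qquad\beta=-\frac{b'}b.
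\]

\begin{lemma}\label{l:h}
As $s\to\infty$, we have
\begin{gather}
b\sim\sigma/s,\qquad\beta\sim1/s,\qquad b^{(j)},\beta^{(j)}=O(s^{-1-j})\quad(j\ge0),\label{e:b}\\
f(h)=e^{2s}h',\qquad f'(h)=(2-b)e^{2s},\qquad F(h)\sim\tfrac12e^{2s}h'^2.\label{e:fh}
\end{gather}
Moreover, $|f^{(j)}(\zeta)|\le Ce^{2s}h'(s)^{1-j}$ for $j\le2$ and complex $\zeta$ with $|\zeta-h(s)|\le h'(s)$.
\end{lemma}
\begin{proof}
The first two identities in \eqref{e:fh} follow by differentiation. Let $Y=g^{-1}$. By (F1), $\tau Y''(\tau)/Y'(\tau)\to-\sigma$. By (F2) and Cauchy's estimates, $|g^{(j)}|\le C_jg'^j/g^{j-1}$. Hence $Y^{(j+1)}/Y'=O(\tau^{-j})$. With $\tau=g(h(s))$, a substitution and an integration by parts give
\[
b=2-g'(h)h'=-2\int_0^\infty e^{-x}\frac{Y''(\tau+x)}{Y'(\tau)}\,dx,\qquad\frac{d\tau}{ds}=2-b.
\]
Thus $\tau\sim2s$, $b\sim\sigma/s$ and $b^{(j)}=O(s^{-1-j})$. Interpolation gives $b'\sim-\sigma/s^2$, and \eqref{e:b} follows. The formula for $F$ follows from $(F(h))'=e^{2s}h'^2$.

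Finally, $|g'|\le C/h'(s)$ on the disc $|\zeta-h(s)|\le2h'(s)$. So $|f|\le Cf(h(s))$ there, and Cauchy's estimates finish the proof.
\end{proof}

In particular, $h'$ is decreasing and $h'(xs)/h'(s)\to x^{-\sigma}$ locally uniformly in $x>0$. Fix a large $s_0$ such that $f\le f(h(s))$ on $[0,h(s)]$ for $s\ge s_0$, and
\begin{equation}\label{e:potter}
h'(s)/h'(s')\le(s'/s)^2\le(1+s'-s)^2\qquad(s_0\le s\le s').
\end{equation}

\subsection{The solution set}
\begin{lemma}\label{l:branch}
The parameter $\la$ is bounded on $\mathcal S$. The components of $\mathcal S$ are path connected, and one of them is an unbounded branch.
\end{lemma}
\begin{proof}
The bound follows from (F0) by testing with the first eigenfunction.

By Hopf's lemma and (F2), the map $u\mapsto f(u)$ is analytic from a neighborhood of any solution in $C^1_0(\bar\Omega)$ to $L^\infty(\Omega)$. By Lyapunov--Schmidt reduction, $\mathcal S$ is locally homeomorphic to a finite dimensional real analytic set. Hence it is locally path connected.

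Rabinowitz's theorems \cite{R} give an unbounded continuum of positive solutions. It issues from $(0,0)$ if $f(0)>0$, and from $(\la_1(\Omega)/f'(0),0)$ if $f(0)=0$. Near this end point it is a single arc, by the implicit function theorem or by \cite{CR}. So it stays connected when the end point is removed.
\end{proof}

\subsection{Identities and mass estimates}
For $(\la,u)\in\mathcal S$, put
\[
d\mu=\la f(u)\,dx,\qquad d\mu_F=\la F(u)\,dx,\qquad t(r)=-\log(\sqrt\la\,r).
\]

\begin{lemma}\label{l:mass}
There are $\delta_0>0$ and $r_0\in(0,\delta_0/10)$ such that every solution has the following properties.
\begin{enumerate}
\item[(i)] $t(r_0)\ge2s_0$ and $\mu(\Omega)\le Ch'(t(r_0))$. Moreover, $u<h(t(r_0))$ within distance $\delta_0$ of $\partial\Omega$.
\item[(ii)] If $\dist(x_0,\partial\Omega)\ge\delta_0$ and $r\le r_0$, then $\mu(B_r(x_0))\le Ch'(t(r))$. Uniformly in the solution and in $x_0$,
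\begin{equation}\label{e:sharp}
\mu(B_r(x_0))\le(4\pi+o(1))h'(t(r))\quad\text{as }r\to0.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{e:fh}, we have $F(u)\le(\frac12+o(1))h'(s)f(u)+e^{2s}$ for all $u\ge0$ as $s\to\infty$. Take $t=t(r)$ and $s=t-\sqrt t$. For any set $A$ of area at most $Cr^2$, we get
\begin{equation}\label{e:muF}
\mu_F(A)\le(\tfrac12+o(1))h'(t)\mu(A)+o(h'(t)^2)\quad\text{as }t\to\infty.
\end{equation}

Let $X$ be the image of the dilation field of the unit disc under a Riemann map onto $\Omega$. It is holomorphic, and $X\cdot n\ge c$ on $\partial\Omega$. The Pohozaev identity reads
\[
\frac12\int_{\partial\Omega}|\nabla u|^2X\cdot n=\int_\Omega\operatorname{div}X\,d\mu_F.
\]
Hence $\mu(\Omega)^2\le C\mu_F(\Omega)$. For any fixed small $r_0$, \eqref{e:muF} now gives $\mu(\Omega)\le Ch'(t(r_0))$ and $\mu_F(\Omega)\le Ch'(t(r_0))^2$.

In a smooth planar domain, positive solutions with a nonnegative locally Lipschitz nonlinearity satisfy $u\le C\int_\Omega u$ in a boundary strip. The strip and the constant depend only on $\Omega$. This is the boundary estimate obtained from the Kelvin transform and moving planes \cite{GNN,DLN}. Since $\int u\le C\mu(\Omega)\le C$, we obtain (i) after decreasing $r_0$.

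For (ii), take $x_0=0$. Let $X=\chi(x)\min\{1,R/|x|\}x$, where $\chi$ is a fixed cutoff that equals $1$ on $B_{\delta_0/4}$ and is supported in $B_{\delta_0/2}$. Green's formula and symmetrization give
\[
\int\operatorname{div}X\,d\mu_F=-\int X\cdot\nabla u\,d\mu
=\frac1{4\pi}\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}\,d\mu\,d\mu+O(R\mu(\Omega)^2).
\]
The projection $x\mapsto\min\{1,R/|x|\}x$ is a monotone map. It differs from $X$ by a field with Lipschitz constant $O(R)$. Therefore
\begin{equation}\label{e:mor}
\frac{\mu(B_R)^2}{4\pi}\le2\mu_F(B_R)+C\int_{\Omega\setminus B_R}\frac R{|x|}\,d\mu_F+CR\mu(\Omega)^2.
\end{equation}
Let $M=\sup_{r\le r_0}\mu(B_r)/h'(t(r))$, which is finite for each solution. Summing \eqref{e:muF} over dyadic balls and using \eqref{e:potter}, we find
\[
\int\min\{1,R/|x|\}\,d\mu_F\le C(1+M)h'(t(R))^2.
\]
So \eqref{e:mor} gives $M^2\le C(1+M)$, and hence $M\le C$.

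Let $M^*$ be the upper limit, as $r\to0$, of the supremum of $\mu(B_r(x_0))/h'(t(r))$ over all solutions and all $x_0$. Average \eqref{e:mor} over $R\in[r,Lr]$ with respect to $dR/R$. The average of the middle term on the right is at most $C(\log L)^{-1}\int\min\{1,Lr/|x|\}d\mu_F$. Thus
\[
(M^*)^2/4\pi\le M^*+C/\log L.
\]
Letting $L\to\infty$ proves \eqref{e:sharp}.
\end{proof}

Green's formula, this lemma and \eqref{e:potter} show that, for $x\in\bar B_r(x_0)$ and $2\le L\le r_0/r$,
\begin{equation}\label{e:green}
\nabla u(x)=-\frac1{2\pi}\int_{B_{Lr}(x_0)}\frac{x-y}{|x-y|^2}\,d\mu(y)+O\Big(\frac{h'(t(r))}{r\sqrt L}\Big).
\end{equation}

\section{Concentration estimates without symmetry}\label{s:con}
Define the local length scale $\varrho(x)$ by
\[
h\big(t(\varrho(x))\big)=\max\{u(x),h(s_0)\}.
\]
Around a point $\xi$, we use the coordinates $t=t(|x-\xi|)$ and the polar angle $\varphi$. The mean of $u$ over $\varphi$ is denoted by $v(t)$. It is concave, and $v'(t(r))=\mu(B_r(\xi))/2\pi$. We put $t_*=h^{-1}(u(\xi))$.

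\begin{proposition}\label{p:con}
There are positive constants $d_0,M_0,T_0,\vartheta,c_0$ with the following properties. Call $\xi$ a \emph{peak} of $u$ if $u(\xi)>M_0$ and $\xi$ maximizes $u$ on $B_{d_0}(\xi)$. Let $(\la,u)\in\mathcal S$ have a peak $\xi$.
\begin{enumerate}
\item[(i)] We have $\la\ge c_0$, and $\xi$ is the only maximum point of $u$ in $\bar B_{4d_0}(\xi)\subset\Omega$. Every $x$ with $u(x)>M_0$ lies within $\min\{d_0,C\varrho(x)\}$ of a peak.
\item[(ii)] We have $v(t_*)\ge h(t_*-C)$. For $T_0\le t\le t_*$,
\[
h(\vartheta t)\le v(t)\le h(t+C),\qquad c_0h'(t)\le v'(t)\le3h'(t).
\]
\item[(iii)] For $t\ge T_0$,
\[
|u-v|+|\nabla_{t,\varphi}(u-v)|+|v''+e^{-2t}f(v)|\le Ce^{-3t/4}.
\]
\end{enumerate}
\end{proposition}

By (i), the number of peaks is bounded. Also, a peak moves continuously with the solution as long as its height exceeds $M_0$.

\subsection{Isolated peaks and limit profiles}
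Let $(\la_n,u_n)$ be a sequence of solutions.

\begin{lemma}\label{l:iso}
Suppose that $\xi_n$ maximizes $u_n$ on $B_{R_n}(\xi_n)$, where $R_n\le r_0$, and that $|x-\xi_n|\le C_1\varrho_n(x)$ in this ball. Let $\varrho_n(\xi_n)\le r_n=o(R_n)$ and $t_n=t(r_n)$. Then, for large $n$,
\[
v_n(t_*)\ge h(t_*-C),\qquad v_n(t_n)\ge h(\vartheta t_n),\qquad v_n'(t_n)\ge c_0h'(t_n).
\]
The constants depend only on $f$, $\Omega$ and $C_1$.
\end{lemma}
\begin{proof}
We drop the index from $u_n$ and $v_n$. The hypothesis gives $u\le h(t+C)$, and hence $e^{-2t}f(u)\le Ch'(t)$. By \eqref{e:green},
\begin{equation}\label{e:grad}
|x-\xi_n||\nabla u|\le Ch'(t)\quad\text{in }B_{R_n/2}(\xi_n).
\end{equation}
Since $u\le h(t_*)$, the same formula gives $|\nabla u|\le Ch'(t_*)/\varrho_n(\xi_n)$ on the ball of radius $\varrho_n(\xi_n)$. So $u\ge h(t_*-C)$ on that ball, and $v'(t_*)\ge ch'(t_*)$.

As $\sigma>1/2$, we can fix $\vartheta\in(0,1)$ with $\int_\vartheta^1x^{-\sigma}dx>2$. Call $\tau$ a \emph{contact time} if $v(\tau)\ge h(\tau-\sqrt\tau)$. Thus $t_*$ is a contact time. Given $t\in[t_n,t_*]$, let $\tau$ be the first contact time in $[t,t_*]$.

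For $t\le t'<\tau$, \eqref{e:grad} gives $u\le h(t'-\sqrt{t'}/2)$ on the corresponding circle. Hence $|v''(t')|\le e^{-\sqrt{t'}}$. With \eqref{e:sharp}, this shows that $v'\le(2+o(1))h'(\tau)$ on $[\max\{t,\vartheta\tau\},\tau]$. On this interval, therefore,
\[
v\ge h(\tau-\sqrt\tau)-(2+o(1))\tau h'(\tau)>h(\vartheta\tau).
\]
If $t\le\vartheta\tau$, then $\vartheta\tau$ would be an earlier contact time. So $\tau\le t/\vartheta$, and $v(t)\ge h(\vartheta t)$.

If $2t_n\le t_*$, choose a contact time $\tau\in[2t_n,2t_n/\vartheta]$. By concavity,
\[
v'(t_n)\ge\frac{h(\tau-\sqrt\tau)-h(t_n+C)}{\tau-t_n}\ge\frac12h'(\tau)\ge c_0h'(t_n).
\]
Otherwise $v'(t_n)\ge v'(t_*)\ge c_0h'(t_n)$.
\end{proof}

Given $x_n$ with $\dist(x_n,\partial\Omega)\ge\delta_0$ and $r_n\to0$, put $t_n=t(r_n)$ and
\begin{equation}\label{e:w}
w_n(y)=\frac2{h'(t_n)}\big(u_n(x_n+r_ny)-h(t_n)\big)+\log2.
\end{equation}
Where $w_n$ is bounded above, Lemma \ref{l:h} shows that each of
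\begin{equation}\label{e:ew}
-\Delta w_n,\qquad\la_nr_n^2f'(u_n),\qquad\frac{4\la_nr_n^2F(u_n)}{h'(t_n)^2},\qquad\frac{2r_n^2}{\varrho_n^2}
\end{equation}
equals $e^{w_n}+o(1)$.

\begin{lemma}\label{l:lim}
Suppose that $w_n$ is locally bounded above outside a discrete set $Z$. Suppose also that the weak limit of $-\Delta w_n$ has an atom of mass at least $c>0$ at each point of $Z$. Then $Z$ has at most one point. Along a subsequence, locally outside $Z$, either $e^{w_n}\to0$ uniformly, or $w_n\to w$ in $C^2$ with
\begin{equation}\label{e:bub}
|y-y_0|^2e^{w}=\frac{a^2}2\sech^2\Big(\frac a2\log|y-y_0|+\mathrm{const}\Big).
\end{equation}
In the latter case, either $Z=\emptyset$ and $a=2$, or $Z=\{y_0\}$ and $0<a<2$.
\end{lemma}
\begin{proof}
By \eqref{e:sharp}, the limit measure has total mass $2\pi\gamma$ with $\gamma\le4$. So $Z=\{y_i\}$ is finite. By \eqref{e:green}, $\nabla w_n$ converges outside $Z$ to the Newtonian field $\nabla w$ of this measure. Thus
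\[
-\Delta w=\iota e^w+2\pi\sum\gamma_i\delta_{y_i},\qquad\gamma_i>0,
\]
where $\iota=0$ if $w_n\to-\infty$, and $\iota=1$ if $w_n\to w$.

A solution of $-\Delta w=e^w$ in a punctured disc with $e^w\in L^1$ has the form $-\gamma'\log|y|+O(1)$ with $\gamma'<2$ \cite{CW}. Hence, for both values of $\iota$, we have $w=-\gamma_i\log|y-y_i|+O(1)$ near $y_i$, and $w=-\gamma\log|y|+O(1)$ near infinity. If $\iota=1$, then also $\gamma_i<2<\gamma$.

Regard $y$ as a complex variable. The function $\mathcal Q=w_{yy}-\frac12w_y^2$ is holomorphic outside $Z$. By scaled elliptic estimates,
\[
(y-y_i)^2\mathcal Q\to\tfrac18\gamma_i(4-\gamma_i)\ \text{ at }y_i,\qquad y^2\mathcal Q\to\tfrac18\gamma(4-\gamma)\ \text{ at }\infty.
\]
In complex notation, the form $u_x^2\,dx-\frac\la2F(u)\,d\bar x$ is closed in $\Omega$. Passing to the limit on a circle around $y_i$, we obtain
\[
\oint\mathcal Q\,dy=-\frac12\oint\Big(w_y^2\,dy-\frac\iota2e^w\,d\bar y\Big)=0.
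\]
Therefore $8\mathcal Q=\sum\gamma_i(4-\gamma_i)(y-y_i)^{-2}$, and
\begin{equation}\label{e:gam}
\gamma(4-\gamma)=\sum\gamma_i(4-\gamma_i).
\end{equation}

Suppose that $Z$ has at least two points. If $\iota=0$, then $\gamma=\sum\gamma_i$, which contradicts \eqref{e:gam}. If $\iota=1$, put $\gamma_\infty=4-\gamma\in[0,2)$. Then \eqref{e:gam} gives $\gamma_\infty>\gamma_i$ for every $i$, and hence $\gamma_\infty>\sum\gamma_i$. But $e^w|dy|^2$ is a metric of constant positive curvature on the sphere with at least three cone points, whose angle deficits $\pi\gamma_i$ and $\pi\gamma_\infty$ lie in $(0,2\pi)$. By Luo--Tian \cite{LT}, each deficit of such a metric is smaller than the sum of the others. This is a contradiction.

Finally, \eqref{e:bub} is the classification of finite mass solutions with no atom \cite{CL} or with one positive atom \cite{PT}.
\end{proof}

\subsection{Proof of Proposition \ref{p:con}}
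\emph{Step 1: separation.} Suppose that $\{\varrho\le r_0\}$ is nonempty. Let $p_1$ maximize $u$. Inductively, let $p_{j+1}$ maximize $u$ among the points with
\[
\varrho(x)\le r_0,\qquad\dist(x,\{p_1,\dots,p_j\})\ge3\varrho(x).
\]
The process stops with a finite set $\mathcal P$ such that
\begin{equation}\label{e:sel}
|p_i-p_j|\ge3\max\{\varrho(p_i),\varrho(p_j)\}\quad(i\ne j),\qquad\dist(x,\mathcal P)\le C\varrho(x)\quad\text{in }\Omega.
\end{equation}
We claim that the mutual distances in $\mathcal P$ have a positive lower bound that is independent of the solution.

Otherwise, let $r_n\to0$ be the least distance, and rescale by \eqref{e:w} at one point of a closest pair. The rescaled sets converge to a $1$-separated set, outside which $w_n$ is locally bounded above. After a diagonal extraction, let $Z$ consist of those of its points near which $\sup w_n\to\infty$.

For a point of $Z$, let $p_n\in\mathcal P_n$ be the corresponding point, and let $\xi_n$ maximize $u_n$ on $\bar B_{r_n/2}(p_n)$. By \eqref{e:sel}, $|x-\xi_n|\le2C\varrho_n(x)$ on this ball. Apply Lemma \ref{l:iso} at radii whose ratio to $r_n$ tends to zero slowly. It gives an atom of mass at least $4\pi c_0$. So Lemma \ref{l:lim} applies.

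Each of the two limit points of the closest pair either belongs to $Z$ or has $\liminf e^{w_n}\ge18$. At most one belongs to $Z$, so \eqref{e:bub} holds. As $|y-y_0|^2e^w\le2$, both points lie within $1/3$ of $y_0$. Their distance is $1$, and this contradiction proves the claim.

\emph{Step 2: proof of (i) and (ii).} Choose $d_0\le r_0/10$ such that every $\mathcal P$ is $10d_0$-separated. If $\max u_n\to\infty$, then $\min\varrho_n\to0$, because $\la f(u)\le C\varrho^{-2}$. Lemma \ref{l:iso} then applies at a maximum point, with $R_n=d_0$. It shows that $v_n(t(r_n))\to\infty$, however slowly $r_n\to0$.

On the other hand, Green's formula gives $v_n(t(r))\le C\mu_n(\Omega)\log(1/r)$. If $\la_n\to0$, then $\mu_n(\Omega)\to0$ by Lemma \ref{l:mass}, a contradiction. Hence $\la\ge c_0$ when $M_0$ is large.

Now every $x$ with $u(x)>M_0$ lies within $C\varrho(x)\le d_0/10$ of $\mathcal P$. So a peak $\xi$ maximizes $u$ on $\bar B_{4d_0}(\xi)$, and $|x-\xi|\le C\varrho(x)$ there. At the scale $\varrho(\xi)$, Lemma \ref{l:lim} gives $C^2$ convergence to a regular bubble as $u(\xi)\to\infty$. Hence the maximum point is unique for large $M_0$. This proves (i). Assertion (ii) follows by contradiction from Lemma \ref{l:iso} and \eqref{e:sharp}.

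\emph{Step 3: proof of (iii).} We claim that $|u_\varphi|\le C|x-\xi|^{3/4}$ in $\bar B_{d_0}(\xi)$. Otherwise, the maximum of the quotient tends to infinity along a sequence. By \eqref{e:grad}, it is attained at radii $r_n\to0$.

Rescale by $r_n$ and normalize. We obtain $\phi\not\equiv0$ with zero circular means such that
\[
-\Delta\phi=W\phi\quad\text{in }\R^2\setminus\{0\},\qquad|\phi|\le|y|^{3/4}.
\]
By Lemmas \ref{l:iso} and \ref{l:lim}, either $W=0$, which we regard as the case $a=0$, or $W=e^w$ as in \eqref{e:bub}. Here $y_0=0$, because the origin is either an atom or a maximum point.

In the variable $\tau=\log|y|$, a Fourier mode of order $j\ge1$ that decays at $-\infty$ is a multiple of
\[
e^{j\tau}\Big(j-\frac a2\tanh\big(\frac a2\tau+\mathrm{const}\big)\Big).
\]
The growth bound excludes this mode unless $a=2$ and $j=1$. In that case the mode has nonzero gradient at the origin, and the convergence to $\phi$ is $C^1$ across the origin. But $\nabla u(\xi)=0$ implies $\nabla u_\varphi(\xi)=0$. This proves the claim.

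Thus $|u-v|\le Ce^{-3t/4}$. Since $e^{-2t}|f'|\le C$ on $[0,h(t+C)]$, the other estimates in (iii) follow from the equation $u_{tt}+u_{\varphi\varphi}+e^{-2t}f(u)=0$. \qed

\section{Oscillation estimates at a peak}\label{s:osc}
We study the equation
\begin{equation}\label{e:ode}
v''+e^{-2t}f(v)=\mathsf e(t),\qquad|\mathsf e(t)|\le Ce^{-3t/4},
\end{equation}
enlarging $T_0$ and $M_0$ when necessary. Write
\[
v=h(s),\qquad\omega=s'-1,\qquad y=2(s-t)-\log b(s).
\]
When $s$ is comparable to $t$, the equation becomes
\begin{equation}\label{e:sys}
\omega'=b\,[(1+\omega)^2-e^y]+O(t^2|\mathsf e|),\qquad y'=2\omega+\beta(1+\omega),
\end{equation}
where $b$ and $\beta$ are evaluated at $s$.

\subsection{The singular profile and nearby solutions}
\begin{lemma}\label{l:V}
Equation \eqref{e:ode} with $\mathsf e=0$ has a solution $V=h(s_V)$ on $[T_0,\infty)$ such that
\[
s_V=t+\tfrac12\log b(t)+o(1),\qquad y_V=O(1/t),\qquad\omega_V=-\tfrac12\beta(t)+O(t^{-3/2}).
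\]
\end{lemma}
\begin{proof}
Put
\[
\tilde\omega=\omega+\frac\beta2,\qquad\tilde y=y+\beta-\frac{\beta'(s)}{2b},\qquad\tilde E=\frac{\tilde\omega^2}b+e^{\tilde y}-1-\tilde y.
\]
While $\tilde E\le1/t$, we have $s=t+O(\log t)$, and \eqref{e:b} and \eqref{e:sys} give
\[
\tilde\omega'=b\,[1-e^{\tilde y}+2\tilde\omega+O(t^{-3/2})],\qquad\tilde y'=2\tilde\omega+O(t^{-2}).
\]
Hence
\[
\tilde E'=4\tilde\omega^2+\beta(1+\omega)\frac{\tilde\omega^2}b+O(t^{-2}\tilde E^{1/2})\ge-Ct^{-2}\tilde E^{1/2}.
\]
So the solution with $\tilde E(T)=0$ satisfies $\tilde E^{1/2}\le C/t$ on $[T_0,T]$. Let $T\to\infty$ along a subsequence.
\end{proof}

Let $v$ solve \eqref{e:ode}. Put $D=v-V$, and suppose that $\delta=|D|/h'(t)$ is small. With $A=b(t)^{-1/2}$, define
\[
\mathcal U(t,D)=e^{-2t}[F(V+D)-F(V)-f(V)D],\qquad
\mathcal J=A\big(\tfrac12D'^2+\mathcal U\big)-\tfrac12A'DD'.
\]

\begin{lemma}\label{l:J}
We have
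\begin{gather}
\mathcal J=\big(\tfrac12+O(\delta+t^{-1/2})\big)A\,(D'^2+2b(t)D^2),\label{e:J1}\\
|\mathcal J'|\le C(\delta/t+t^{-3/2})\mathcal J+C|\mathsf e|(A\mathcal J)^{1/2}.\label{e:J2}
\end{gather}
\end{lemma}
\begin{proof}
If $V+D=h(s)$, then $s-s_V=O(\delta)$ and $\mathcal U_{DD}=(2-b(s))e^{2(s-t)}$. This gives \eqref{e:J1} and $D\mathcal U_D=(2+O(\delta))\mathcal U$.

At fixed $D$, we have $\partial_ts=V'/h'(s)=1+\omega_V+O(\delta/t)$. Therefore
\[
\partial_t\log\mathcal U_{DD}=-\beta(t)+O(\delta/t+t^{-3/2}),
\]
and the same formula holds for $\mathcal U_t/\mathcal U$. Finally,
\[
\mathcal J'=A'\mathcal U+A\mathcal U_t+\tfrac12A'D\mathcal U_D-\tfrac12A''DD'+\mathsf e\,(AD'-\tfrac12A'D).
\]
Since $A'=\beta(t)A/2$ and $A''=O(A/t^2)$, the leading terms cancel, and \eqref{e:J2} follows.
\end{proof}

The same computation applies to the linearization at $V$, with $\delta=\mathsf e=0$. There $\mathcal J$ converges, as $t\to\infty$, to a positive definite quadratic form in $(a_0,a_1)=(D(T_0),D'(T_0))$. Choose linear coordinates $z=(z^1,z^2)$ for $(a_0,a_1)$ such that this form is a multiple of $|z|^2$ and
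\begin{equation}\label{e:z}
\pi(a_1\,da_0-a_0\,da_1)=z^1dz^2-z^2dz^1.
\end{equation}
Let $V_z$ solve \eqref{e:ode} with $\mathsf e=0$ and Cauchy data $(V,V')(T_0)+(a_0,a_1)$.

Solutions of the linearized equation and their derivatives are $O(t^{1/4})$. Also, $e^{-2t}|f''|\le Ct$ near $V$. So Duhamel's formula shows that, for large $T$, $V_z$ exists on $[T_0,T+1]$ and is holomorphic in $z\in\mathbb C^2$ for $|z|<T^{-10}$, with
\begin{equation}\label{e:Vz}
\|V_z-V\|_{C^1}\le T|z|.
\end{equation}
Moreover, $V_z-V$ differs from its linear part by at most $T^5|z|^2$ in $C^1$. The same argument works backward from Cauchy data of size at most $T^{-20}$ at $t=T$.

\subsection{Amplitude and phase}
Put $\nu=2\sigma+\frac12\in(\frac32,\frac52]$.

\begin{proposition}\label{p:osc}
To each peak one can attach $z\in\R^2\setminus\{0\}$ and a real argument $\Theta$ of $z$. Both depend continuously on $(\la,u,\xi)$ and have the following properties.
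\begin{enumerate}
\item[(i)] We have $c\log t_*\le\log(1/|z|)\le C\log t_*$. With $T_*=(\log t_*)^2$,
\[
|v-V_z|+|v'-V_z'|\le Ce^{-3t/4}\quad\text{on }[T_0,T_*].
\]
\item[(ii)] We have $\Theta=\pm(1+o(1))K(|z|)$ uniformly as $t_*\to\infty$. The sign and the function $K$ do not depend on the peak. As $\e\to0$, we have $K(\e)\ge\e^{-1/3}$, and $K(x\e)/K(\e)\to x^{-1/\nu}$ locally uniformly in $x>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
We argue along an arbitrary sequence of peaks with $t_*\to\infty$. Put
\[
E=\omega^2/b+e^y-1-y.
\]
By Proposition \ref{p:con}, on $[T_0,t_*]$ we have $\vartheta t\le s\le t+C$, $c\le1+\omega\le C$ and $E\le Ct$. Also $E(t_*)\ge ct_*$. In Steps 1 and 2 we omit terms that are exponentially small in $t$.

\emph{Step 1: large amplitudes.} Let $\mathcal K=\omega^2+b(e^y-1)-b(1+\omega)^2y$. From \eqref{e:sys},
\[
\mathcal K'=b(1+\omega)\big\{2bye^y-(2b-\beta)(1+\omega)^2y-\beta\omega(2+\omega)\big\}.
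\]
Since $2b-\beta\sim(2\sigma-1)/s$ is positive, we get
\[
\mathcal K'\ge\frac{c|y|(1+e^y)-C}{t^2},\qquad
\Big(\frac{y\omega}t\Big)'\ge\frac{2\omega^2}t-\frac{C+C|y|(1+e^y)}{t^2}.
\]
For a small constant $c_1>0$, the function $\mathcal L=\mathcal K+c_1y\omega/t$ therefore satisfies
\[
t^2\mathcal L'\ge cE-C,\qquad cE-C\le t\mathcal L\le CE+C.
\]
Once $t\mathcal L$ is large, it stays large, and $\mathcal L'\ge c\mathcal L/t$. So there are $E_0,c_2>0$ such that
\begin{equation}\label{e:grow}
E(t)\ge c(t/t_1)^{1+c_2}\qquad(t_1\le t\le t_*),
\end{equation}
where $t_1$ is the first time at which $E\ge E_0$. Taking $t=t_*$ gives $ct_*^c\le t_1\le t_*$. In particular, $t_1\to\infty$ and $E(t_1)=E_0$.

\emph{Step 2: averaging.} Suppose that $E$ stays in a compact subset of $(0,\infty)$ and that $t$ is large. Put $P=\omega\sqrt{2/b}$ and $d\tau=\sqrt{2b}\,dt$. Then $E=\frac12P^2+e^y-1-y$, and
\begin{gather*}
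\frac{dy}{d\tau}=P+o(1),\qquad\frac{dP}{d\tau}=1-e^y+o(1),\\
E'=2\omega^2(2+\omega)+\beta(1+\omega)\Big(\frac{\omega^2}b+e^y-1\Big)=\frac{\nu P^2+e^y-1+o(1)}t.
\end{gather*}
Let $\mathcal A(E)$ be the area enclosed by the limiting closed orbit in the $(y,P)$-plane. Its period is $\mathcal A'(E)$. Along it, $\oint P^2d\tau=\mathcal A(E)$ and $\oint(e^y-1)d\tau=0$. Hence, over each revolution, the increment of $\log\mathcal A(E)$ is $\nu+o(1)$ times that of $\log t$. Summing over the revolutions, we obtain
\begin{equation}\label{e:av}
E(xt_1)\to\bar E(x),\qquad\text{where }\mathcal A(\bar E(x))=\mathcal A(E_0)x^\nu,
\end{equation}
locally uniformly in $x\in(0,\infty)$. The time $t_*$ is not reached in this range, because $E(t_*)\to\infty$.

\emph{Step 3: small amplitudes.} Let $R(t)=h'(t)^2b(t)^{1/2}$, so that $tR'/R\to-\nu$. Fix a small $\eta>0$. At $t=\eta t_1$, we have
\[
D=\tfrac12h'(t)(y+o(1)),\qquad D'=h'(t)(\omega+o(t^{-1/2})).
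\]
We also have $\mathcal A(E)\sim2\pi E$ as $E\to0$. By \eqref{e:J1} and \eqref{e:av}, the ratio $\mathcal J(\eta t_1)/R(t_1)$ tends to $\mathcal A(E_0)/4\pi$ when first $t_*\to\infty$ and then $\eta\to0$.

Integrate \eqref{e:J2} backward to $T_*$. As long as $\mathcal J\le2\mathcal J(\eta t_1)$, we have
\[
\delta^2\le C\mathcal J/R(t)\le C\eta^\nu\,t/(\eta t_1).
\]
So $\int\delta\,dt/t\le C\eta^{\nu/2}$. The forcing changes $\mathcal J^{1/2}$ by $O(e^{-T_*/2})$, which is $o(R(t_1)^{1/2})$. Thus $\mathcal J$ stays comparable to $R(t_1)$ on $[T_*,\eta t_1]$. Letting $\eta\to0$, we get
\[
\mathcal J(T_*)\sim\mathcal A(E_0)R(t_1)/4\pi.
\]

The Cauchy data of $D$ at $T_*$ are smaller than any power of $1/T_*$. So we can define $z$ by requiring that $V_z$ and $v$ have the same Cauchy data at $T_*$. Then
\begin{equation}\label{e:amp}
|z|^2\sim c_3R(t_1),
\end{equation}
where $c_3>0$ is independent of the sequence. This gives the first part of (i).

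Since $E\le E_0$ on $[T_0,T_*]$, the difference $\psi=v-V_z$ satisfies
\[
|\psi(t)|\le C\int_t^{T_*}(t'-t)\big(|\psi(t')|/t'+e^{-3t'/4}\big)\,dt'.
\]
For large $t$, the first term is absorbed in the weighted supremum norm. On the remaining bounded interval we use Gronwall's inequality. This proves (i).

\emph{Step 4: the phase.} Redefine $D=V_z-V$ on $[T_0,T_*]$. By the previous steps, the continuous curve $(D,D')$, for $T_0\le t\le t_*$, avoids the origin. It ends in $\{D>0\}$, since $s(t_*)\ge t_*-C>s_V(t_*)$.

Continue the principal argument of this curve backward from $t_*$, and pass to the coordinates $z$. This defines a continuous argument $\Theta$ of $z$. We have $\Theta=\pm\pi Z+O(1)$, where $Z$ is the number of zeros of $D$ and the sign is fixed. We count the zeros in three ranges.

On $[T_0,\eta t_1]$, the angle of $(D/\sqrt t,D')$ has speed $O(t^{-1/2})$. Here the forcing is negligible by the lower bound for $\mathcal J$. This range contributes $O(\sqrt{\eta t_1})$ zeros.

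On $[\eta t_1,t_1/\eta]$, the zeros are the points where $y=y_V$. There are two in each revolution. So their number is
\[
(1+o(1))\sqrt{t_1}\int_\eta^{1/\eta}\frac{2\sqrt{2\sigma/x}}{\mathcal A'(\bar E(x))}\,dx.
\]

At a zero $t\ge t_1/\eta$, we have $|\omega|\ge c\sqrt{E/t}$, and $\omega$ has the sign of $D'$. Since $\omega'\le C/t$, a zero with $D'<0$ is followed by no other zero for a time $c\sqrt{tE}$. By \eqref{e:grow} and $E\le Ct$, the interval $[t,2t]\cap[T_0,t_*]$ contains at most $C\sqrt{t_1}(t/t_1)^{-c_2/2}$ zeros. The last range thus contributes $O(\eta^{c_2/2}\sqrt{t_1})$ zeros.

Letting $\eta\to0$, we obtain $|\Theta|\sim c_4\sqrt{t_1}$, with a constant $c_4\in(0,\infty)$ independent of the sequence. Define $K(\e)=c_4\sqrt t$, where $c_3R(t)=\e^2$. Then (ii) follows from \eqref{e:amp} and $tR'/R\to-\nu$.
\end{proof}

\section{Reduction near singular solutions}\label{s:red}
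Fix an unbounded branch $\mathcal C$. Let $k\ge1$ be the largest integer such that $\mathcal C$ contains solutions with $k$ arbitrarily high peaks. Choose $M_1>M_0$ such that no solution in $\mathcal C$ has more than $k$ peaks higher than $M_1$.

Let $\mathcal C_\e$ be the set of \emph{labelled solutions} $(\la,u,\xi)$ such that $(\la,u)\in\mathcal C$, the vector $\xi=(\xi_1,\dots,\xi_k)$ lists $k$ distinct peaks higher than $M_1$, and
\[
|z|:=\max_i|z_i|\le\e.
\]
Here $z_i$ and $\Theta_i$ are attached to $\xi_i$ by Proposition \ref{p:osc}. The sets $\mathcal C_\e$ are nonempty, and the $k$ heights tend to infinity uniformly as $\e\to0$.

By Propositions \ref{p:con} and \ref{p:osc}, any sequence of labelled solutions with $|z|\to0$ has a subsequence converging to some $(\la^0,U,\xi^0)$. The convergence is in $L^1(\Omega)$ and in $W^{2,4}_{\rm loc}(\bar\Omega\setminus\{\xi_i^0\})$. Near each $\xi_i^0$,
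\begin{equation}\label{e:U}
|U-V|+|\nabla_{t,\varphi}(U-V)|\le Ce^{-3t/4}.
\end{equation}
So $(\la^0,U)$ is a singular solution. The set of all these limits is compact.

Put $\alpha=\sum_i(z_i^1dz_i^2-z_i^2dz_i^1)$.

\begin{proposition}\label{p:red}
There are finitely many real functions $S_a(\la,\zeta,z)$ with the following properties. Each is a polynomial in $z\in\R^{2k}$ whose coefficients are analytic near a compact Euclidean box $\mathcal B_a$ in the variables $(\la,\zeta)$. For each small $\e$, there is a continuous function $S^\e$ on $\mathcal C_\e$. For every element of $\mathcal C_\e$, there are $a$ and $\zeta$ with $(\la,\zeta)\in\mathcal B_a$ such that, at $(\la,\zeta,z)$,
\begin{equation}\label{e:red}
|S^\e-S_a|\le\e^3,\qquad|d_{\zeta,z}S_a-\alpha|\le\e^3.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: the energy.} For one peak, put
\[
\mathcal E_T(z)=2\pi\int_{T_0}^T\big(\tfrac12V_z'^2-e^{-2t}F(V_z)\big)dt+2\pi V'(T_0)a_0+\pi a_0a_1.
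\]
Integration by parts and \eqref{e:z} give
\begin{equation}\label{e:dE}
d\mathcal E_T=2\pi V_z'(T)\,dV_z(T)-(z^1dz^2-z^2dz^1).
\end{equation}
With $T=\lceil20\log(1/\e)\rceil$, define
\[
S^\e=\int_{\Omega\setminus\bigcup_iB(\xi_i,\,e^{-T}/\sqrt\la)}\big(\tfrac12|\nabla u|^2-\la F(u)\big)dx-\sum_i\mathcal E_T(z_i).
\]
By compactness, it suffices to construct one function $S_a$ that works near a given limit $(\la^0,U,\xi^0)$. In Steps 2 and 3, $T$ is any large integer.

\emph{Step 2: the reduction.} For $\mathbf p=(\la,\xi)$ near $\mathbf p^0=(\la^0,\xi^0)$, let
\[
\Psi_{\mathbf p}(x)=x+\sum_i\chi_i(x)\Big(\xi_i-x+\sqrt{\la^0/\la}\,(x-\xi_i^0)\Big).
\]
The cutoffs $\chi_i$ have disjoint supports in $\Omega$, and $\chi_i=1$ on the \emph{end} $\{t\ge T_0\}$ around $\xi_i^0$. The metric $\mathsf g_{\mathbf p}=\Psi_{\mathbf p}^*(\la|dx|^2)$ is analytic in $\mathbf p$. On the ends it equals $e^{-2t}(dt^2+d\varphi^2)$.

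Extend $t$ smoothly to $\bar\Omega\setminus\{\xi_i^0\}$, with $t\le T_0$ off the ends. Use a reference metric that is cylindrical on the ends, and put
\[
X=\{w\in e^{-t/2}W^{2,4}:w|_{\partial\Omega}=0\},\qquad Y=e^{-t/2}L^4.
\]
Let $D_z=\chi(t)(V_{z_i}-V)$ on the $i$-th end and $D_z=0$ elsewhere. Here $\chi$ is smooth, vanishes for $t\le T_0$, and equals $1$ for $t\ge T_0+1$. With $\mathcal N_{\mathbf p}(u)=e^{-2t}(\Delta_{\mathsf g_{\mathbf p}}u+f(u))$, define
\[
\mathcal F_T(\mathbf p,z,w)=\begin{cases}\mathcal N_{\mathbf p}(U+D_z+w)&\text{for }t\le T,\\ \mathcal N_{\mathbf p}(U+w)&\text{for }t>T.\end{cases}
\]
For $t\ge T_0+1$ and $\psi=U-V+w$, this equals
\begin{equation}\label{e:end}
\psi_{tt}+\psi_{\varphi\varphi}+e^{-2t}[f(\tilde V+\psi)-f(\tilde V)],
\end{equation}
where $\tilde V=V_{z_i}$ for $t\le T$ and $\tilde V=V$ for $t>T$.

On the ends we use Lemma \ref{l:h}, \eqref{e:Vz} and \eqref{e:U}. Near $\partial\Omega$ we use (F2) and Hopf's lemma. They show that $\mathcal F_T$ is a holomorphic map into $Y$, bounded uniformly in $T$, on a complex domain
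\[
|\mathbf p-\mathbf p^0|<r,\qquad|z|<T^{-10},\qquad\|w\|_X<r,
\]
with $r$ independent of $T$. There $\mathcal F_T$ differs by $O(1/T)$ from its restriction to $z=0$, which does not depend on $T$.

The operator $L=\partial_w\mathcal F_T(\mathbf p^0,0,0)$ is asymptotic to $\partial_t^2+\partial_\varphi^2$ on the ends. The weight $1/2$ is not an integer, so $L:X\to Y$ is Fredholm \cite{LM}. Let $\Pi_0$ be a projection onto its kernel. Let $\Pi$ be a projection onto its range along a space of compactly supported functions.

After decreasing $r$, the implicit function theorem gives holomorphic functions $w_T(\mathbf p,z,\mathbf y)$ with
\[
\Pi\mathcal F_T(\mathbf p,z,w_T)=0,\qquad\Pi_0w_T=\mathbf y.
\]
They are defined for $|z|<T^{-10}$ and for $(\mathbf p,\mathbf y)$ in a neighborhood of $(\mathbf p^0,0)$ that is independent of $T$. For small $w$,
\begin{equation}\label{e:stab}
\|w-w_T(\mathbf p,z,\Pi_0w)\|_X\le C\|\Pi\mathcal F_T(\mathbf p,z,w)\|_Y.
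\end{equation}

Far out on the ends, \eqref{e:end} vanishes for $w=w_T$. It is then a linear equation for $\psi$ with potential $O(1/t)$. There is no integer in $[\frac12,\frac34]$, so the decay improves to $|\psi|+|\nabla\psi|\le Ce^{-3t/4}$, uniformly in $T$. The maps $\mathcal F_{T+1}$ and $\mathcal F_T$ differ only on $T<t\le T+1$. So \eqref{e:stab} gives
\[
\|w_{T+1}-w_T\|_X\le Ce^{-T/4}.
\]

\emph{Step 3: the analytic function.} With $\tilde u=U+D_z+w$, put
\[
S_T(\mathbf p,z,w)=\int_{t\le T}\big(\tfrac12\mathsf g_{\mathbf p}(\nabla\tilde u,\nabla\tilde u)-F(\tilde u)\big)\,d\mathrm{vol}_{\mathsf g_{\mathbf p}}-\sum_i\mathcal E_T(z_i).
\]
On the ends, the difference of the two energy densities is $O(e^{-t/2})$. So $S_T$ is holomorphic and uniformly bounded. Let $\hat S_T(\mathbf p,z,\mathbf y)=S_T(\mathbf p,z,w_T)$. Then $|\hat S_{T+1}-\hat S_T|\le Ce^{-T/4}$ on the common domain.

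By Cauchy's estimates, the Taylor polynomials of $\hat S_T$ of degree $4$ in $z$ converge as $T\to\infty$. Call the limit $S_a$, and put $\zeta=(\xi,\mathbf y)$. Its coefficients are holomorphic near $(\mathbf p^0,0)$. Let $\mathcal B_a$ be a small real box about this point.

For $T=\lceil20\log(1/\e)\rceil$ and complex $|z|\le2\e$, we have $|\hat S_T-S_a|\le CT^{50}\e^5$. Hence
\begin{equation}\label{e:tay}
|\hat S_T-S_a|+|d\hat S_T-dS_a|=o(\e^3)\quad\text{on }\mathcal B_a\times\{|z|\le\e\}.
\end{equation}

\emph{Step 4: true solutions.} Keep this $T$, and take an element of $\mathcal C_\e$ near the given limit. For small $\e$, we have $T+1\le T_*$ at each of its $k$ peaks. Let $w$ be $u\circ\Psi_{\mathbf p}-U-D_z$, cut off smoothly between $t=T$ and $t=T+1$.

By Propositions \ref{p:con} and \ref{p:osc} and elliptic estimates, $w$ is $O(e^{-3t/4})$ in local $W^{2,4}$ norms. It is also small on compact sets. So $\|w\|_X$ is small. Moreover, $\mathcal F_T(\mathbf p,z,w)$ is supported in $T\le t\le T+1$ and has norm $O(e^{-T/4})$. With $\mathbf y=\Pi_0w$, \eqref{e:stab} gives $\|w-w_T\|_X\le C\e^5$.

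At $(\mathbf p,z,w)$ we have $S_T=S^\e$, and $\tilde u$ solves the equation on $\{t\le T\}$. By \eqref{e:dE},
\[
d_{z,w}S_T=\alpha+\sum_i\int_{t=T}\big(\tilde u_t\,d\tilde u-V_{z_i}'\,dV_{z_i}\big)d\varphi=\alpha+O(e^{-T/2}).
\]
Since $\mathsf g_{\mathbf p}$ does not depend on $\xi$ on the ends, $\partial_\xi S_T$ is an inner variation of the energy of $u$ over all of $\Omega$. It vanishes because $u$ is a classical solution.

Replace $w$ by $w_T$, and use the chain rule and Cauchy's estimates. We find
\[
|\hat S_T-S^\e|+|d_{\zeta,z}\hat S_T-\alpha|\le CT^{20}\e^5.
\]
Together with \eqref{e:tay}, this proves \eqref{e:red}.
\end{proof}

\section{Unbounded multiplicity along a branch}\label{s:proof}
On $\mathcal C_\e$, write
\[
J=(|z_1|^2,\dots,|z_k|^2)/\e^2\in[0,1]^k,\qquad\Theta=(\Theta_1,\dots,\Theta_k).
\]
We use the maximum norm on $\R^k$.

Below, \emph{definable} refers to the o-minimal structure $\R_{\rm an}$ generated by polynomials and analytic functions restricted to compact boxes. We use the following standard facts \cite{DM}.
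\begin{itemize}
\item Definable sets are closed under Boolean operations and projections. Definable maps have definable sections, also in families.
\item Definable sets have cell decompositions, also in families. In particular, each member of a definable family of functions of one variable is piecewise $C^1$ and monotone, with a uniformly bounded number of pieces.
\item As $\e\downarrow0$, a definable function of $\e$ either vanishes eventually or is asymptotic to $c\e^\rho$ for some $c\ne0$ and some rational $\rho$.
\end{itemize}

\subsection{An obstruction to winding}
\begin{lemma}\label{l:key}
There is $\eta_0\in(0,1)$ with the following property. Let $Q>0$ and $m\in\mathbb Z^k$. Then there are a constant $C_*$ and, for small $\e$, sets $\Lambda_\e\subset\R$ of at most $C_*$ points, depending definably on $\e$, such that the following holds. Suppose that $|QJ-m|\le\eta_0$ along a path in $\mathcal C_\e$, and that $m\cdot\Theta$ has oscillation greater than $C_*$ on this path. Then $\la$ is not constant on the path, and takes a value in $\Lambda_\e$.
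\end{lemma}

It is essential that $\eta_0$ does not depend on $Q$ and $m$.

\begin{proof}
\emph{Step 1: almost critical values.} For $\eta>0$, let $\mathcal Y\subset\R^2$ be the set of all points
\[
(\la,\Phi),\qquad\Phi=Q\e^{-2}\big(S_a(\la,\zeta,z)+\rho\big)-m\cdot\theta.
\]
Here $a$ is arbitrary, $z_i=\e\sqrt{J_i}(\cos\theta_i,\sin\theta_i)$, and
\begin{gather*}
(\la,\zeta)\in\mathcal B_a,\qquad\theta\in[0,2\pi]^k,\qquad J\in[0,1]^k,\qquad|\rho|\le\e^3,\\
|QJ-m|\le\eta,\qquad|d_{\zeta,z}S_a-\alpha|\le\e^3.
\end{gather*}
The set $\mathcal Y$ is compact. Regard $\e,Q,m,\eta,\la$ as real parameters. Then the vertical slices $\mathcal Y_\la$ form a single definable family.

Choose $(a,\zeta,\theta,J,\rho)$, and hence $z$, as definable functions of $\Phi\in\mathcal Y_\la$. Up to finitely many points, $\mathcal Y_\la$ is a union of intervals on which $a$ is constant and all these coordinates are $C^1$ and monotone. The number of intervals is bounded independently of all the parameters. Since $\alpha=\e^2J\cdot d\theta$, on each interval we have
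\[
d\Phi=(QJ-m)\cdot d\theta+O(Q\e)(|d\zeta|+|dz|)+Q\e^{-2}d\rho.
\]
The variation of a monotone coordinate is at most the length of its range. So the Lebesgue measure of $\mathcal Y_\la$ is at most $C_2(\eta+Q\e)$, where $C_2$ is independent of all the parameters.

Fix $\eta=\eta_0\in(0,1)$ with $C_2\eta_0<1/2$. Now fix $Q$ and $m$. For small $\e$, every slice $\mathcal Y_\la$ has measure less than $1$.

\emph{Step 2: the exceptional values.} Put $\bar m=\sum|m_i|$. By cell decomposition, there are sets $\Lambda_\e$ of bounded cardinality, definable in $\e$, with two properties. Let $I$ be a single point, or a component of $\R\setminus\Lambda_\e$.
\begin{enumerate}
\item[(a)] Over $I$, the set $\mathcal Y$ is a union of bands $B_1,\dots,B_l$, with $l$ bounded independently of $\e$. Each band is the closed region between two continuous graphs, which may coincide.
\item[(b)] For all $i,i'$ and all integers $j$ with $|j|\le\bar m$, the bands $B_i$ and $B_{i'}+(0,2\pi j)$ meet either in every slice over $I$ or in none.
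\end{enumerate}

Put $B_{i,j}=B_i-(0,2\pi j)$. Form a graph on $\{1,\dots,l\}\times\mathbb Z$ by joining $(i,j)$ to $(i',j')$ when $|j-j'|\le\bar m$ and $B_{i,j}\cap B_{i',j'}\ne\emptyset$.

Fix $\la\in I$. By (b), the slices of the bands in a connected subgraph have an interval as their union. The image of this interval in $\R/2\pi\mathbb Z$ lies in the image of $\mathcal Y_\la$. So the interval has length less than $1$. Consequently, no index $i$ occurs twice in a connected component of the graph. Each component has at most $l$ vertices, and $j$ varies on it by at most $l\bar m$.

\emph{Step 3: paths over $I$.} Take a path in $\mathcal C_\e$ on which $|QJ-m|\le\eta_0$ and $\la\in I$. Along it, put
\[
\Sigma=Q\e^{-2}S^\e-m\cdot\Theta,\qquad j=m\cdot\lfloor\Theta/2\pi\rfloor,
\]
where the integer part is taken componentwise. The function $\Sigma$ is continuous. By Proposition \ref{p:red}, we have $(\la,\Sigma)\in B_{i,j}$ for some $i$. Assign such a vertex $(i,j)$ to each point of the path.

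Near a given point, $j$ differs from its value at that point by at most $\bar m$. So only finitely many bands occur nearby, and they are closed over $I$. Hence the vertex of every sufficiently close point is equal or adjacent to the vertex of the given point.

All the assigned vertices therefore lie in one component of the graph. The oscillation of $m\cdot\Theta$ is then at most $2\pi(l+1)\bar m$. This proves the lemma.
\end{proof}

\subsection{Paths that wind}
For small $\e$, there is a path in $\mathcal C_\e$ on which $|z|$ ranges exactly over $[\e/2,\e]$. Indeed, by Lemma \ref{l:branch}, an element of $\mathcal C_{\e/2}$ can be joined in $\mathcal C$ to a fixed solution. Its $k$ peaks can be followed continuously while $|z|\le\e$. For small $\e$, the fixed solution has no peak of the required height. So $|z|$ reaches $\e$, and we take a suitable subpath.

Fix $\e_n\to0$ and such paths $\Gamma_n\subset\mathcal C_{\e_n}$.

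\begin{lemma}\label{l:wind}
There are $Q>0$, $m\in\mathbb Z^k$ and $c>0$ with the following property. Along a subsequence, $\Gamma_n$ has a subpath on which $|QJ-m|\le\eta_0$ and the oscillation of $m\cdot\Theta$ is at least $cK(\e_n)$.
\end{lemma}
\begin{proof}
Consider the Hausdorff limits, along subsequences, of the $J$-images of subpaths of $\Gamma_n$. Let $\mathcal G$ be the family of those limits that have more than one point. It is nonempty, and its members lie in $\{|J|\ge1/4\}$.

If $J^*\in G\in\mathcal G$, then every neighborhood of $J^*$ contains some $G'\in\mathcal G$ with $J^*\in G'\subset G$. To see this, start at points converging to $J^*$, and follow the subpaths until they first leave a small ball about $J^*$.

Apply this observation at a point with the largest possible number of nonzero coordinates. We obtain $G\in\mathcal G$ on which the set $\mathcal I=\{i:J_i>0\}$ is constant. We identify $J$ with $(J_i)_{i\in\mathcal I}$ and put
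\[
\psi(J)=\big(J_i^{-1/(2\nu)}\big)_{i\in\mathcal I}.
\]
Replacing $G$ by a member of $\mathcal G$ contained in it, we may assume that the affine hull of $\psi(G)$ has the least possible dimension. Let $H$ be the direction space of this hull. Then $\psi(G')$ has the same direction space $H$ for every $G'\in\mathcal G$ with $G'\subset G$.

For distinct $J,J'\in G$, strict monotonicity gives
\[
(J-J')\cdot(\psi(J)-\psi(J'))<0.
\]
So some $J^*\in G$ is not orthogonal to $H$. By Dirichlet's theorem, there are arbitrarily large $Q$ and vectors $m\in\mathbb Z^k$ with $|QJ^*-m|<\eta_0/2$. Such an $m$ vanishes outside $\mathcal I$. If $Q$ is large, it is not orthogonal to $H$.

Fix such $Q$ and $m$. Choose $G'\subset G$ through $J^*$ so small that $|QJ-m|<\eta_0$ on $G'$. The function $m\cdot\psi$ is not constant on $G'$. By Proposition \ref{p:osc}, on the subpaths converging to $G'$ we have, uniformly,
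\[
m\cdot\Theta=\pm K(\e_n)\big(m\cdot\psi(J)+o(1)\big).
\]
These subpaths have the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
\begin{proof}[Proof of Theorem \ref{t:main}]
Take $Q$, $m$ and the subpaths from Lemma \ref{l:wind}. Take $C_*$ and $\Lambda_\e$ from Lemma \ref{l:key}.

The range of $m\cdot\Theta$ on the $n$-th subpath contains at least $cK(\e_n)$ disjoint closed intervals of length $C_*+1$. For each of them, choose a piece of the path on which the range of $m\cdot\Theta$ is exactly that interval. These pieces are pairwise disjoint sets of labelled solutions.

By Lemma \ref{l:key}, the range of $\la$ on each piece is an interval of positive length that contains a point of $\Lambda_{\e_n}$. By the pigeonhole principle, at least $cK(\e_n)/(2C_*)$ of these ranges contain a common closed interval $I_n$ of positive length with an end point $\la_n\in\Lambda_{\e_n}$. A solution has at most $k!$ labellings. Therefore, for every $\la\in I_n$, the branch contains at least
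\[
N_n\ge cK(\e_n)\ge c\e_n^{-1/3}
\]
solutions. They come from $\mathcal C_{\e_n}$, so their maxima tend to infinity uniformly.

For small $\e$, the set $\Lambda_\e$ consists of the values of finitely many definable functions of $\e$. Along a subsequence, $\la_n=\ell(\e_n)$ for one of these functions $\ell$. Since $c_0\le\la_n\le C$, the function $\ell$ has a finite limit $\la^*>0$ as $\e\downarrow0$. We shorten the intervals $I_n$ so that they converge to $\{\la^*\}$. A limit of solutions at $\la_n$ gives the singular solution $(\la^*,U^*)$, as in \eqref{e:U}.

If $\ell(\e)=\la^*$ for small $\e$, then $\la^*\in I_n$ for all large $n$, and (i) holds.

Otherwise $|\ell(\e)-\la^*|\sim c\e^\rho$ for some $\rho>0$. Shorten $I_n$ further so that $|\la-\la^*|\ge|\la_n-\la^*|/2$ on it. After discarding finitely many $n$, (ii) holds with $\kappa=1/(4\rho)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
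These nonlinearities satisfy (F0), (F1) and (F2). Apply Theorem \ref{t:main} to the branch given by Lemma \ref{l:branch}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba} L. Battaglia, Uniform bounds for solutions to elliptic problems on simply connected planar domains, Proc. Amer. Math. Soc. 147 (2019).
\bibitem{CL} W. Chen and C. Li, Classification of solutions of some nonlinear elliptic equations, Duke Math. J. 63 (1991).
\bibitem{CW} K.-S. Chou and T. Y.-H. Wan, Asymptotic radial symmetry for solutions of $\Delta u+e^u=0$ in a punctured disc, Pacific J. Math. 163 (1994).
\bibitem{CR} M. G. Crandall and P. H. Rabinowitz, Bifurcation from simple eigenvalues, J. Funct. Anal. 8 (1971).
\bibitem{Da} E. N. Dancer, Finite Morse index solutions of exponential problems, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008).
\bibitem{DLN} D. G. de Figueiredo, P.-L. Lions and R. D. Nussbaum, A priori estimates and existence of positive solutions of semilinear elliptic equations, J. Math. Pures Appl. 61 (1982).
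\bibitem{DGM} M. del Pino, I. Guerra and M. Musso, A supercritical problem in dimension two, arXiv:2609.22413.
\bibitem{DM} L. van den Dries and C. Miller, Geometric categories and o-minimal structures, Duke Math. J. 84 (1996).
\bibitem{FZ} A. Figalli and Y. R.-Y. Zhang, Uniform boundedness for finite Morse index solutions to supercritical semilinear elliptic equations, arXiv:2106.10959.
\bibitem{FIRT} Y. Fujishima, N. Ioku, B. Ruf and E. Terraneo, Singular solutions of semilinear elliptic equations with exponential nonlinearities on 2-dimensional domains, J. Funct. Anal. 289 (2025).
\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg, Symmetry and related properties via the maximum principle, Comm. Math. Phys. 68 (1979).
\bibitem{JL} D. D. Joseph and T. S. Lundgren, Quasilinear Dirichlet problems driven by positive sources, Arch. Rational Mech. Anal. 49 (1973).
\bibitem{KK} H. Kikuchi and K. Kumagai, Singular solutions and bifurcation diagram of semilinear elliptic equations with general nonlinearity in two dimensions, arXiv:2511.08961.
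\bibitem{K1} K. Kumagai, Bifurcation diagrams of semilinear elliptic equations for supercritical nonlinearities in two dimensions, arXiv:2404.04019.
\bibitem{K2} K. Kumagai, Uniformly boundedness of finite Morse index solutions to semilinear elliptic equations with rapidly growing nonlinearities in two dimensions, arXiv:2505.08702.
\bibitem{K3} K. Kumagai, Uniqueness and nonuniqueness of singular solutions for supercritical elliptic equations in two dimensions, arXiv:2612.21903.
\bibitem{LZ} Y. Y. Li and M. Zhu, Yamabe type equations on three dimensional Riemannian manifolds, Commun. Contemp. Math. 1 (1999).
\bibitem{Lo} P. Lochak, Canonical perturbation theory via simultaneous approximation, Russian Math. Surveys 47 (1992).
\bibitem{LM} R. B. Lockhart and R. C. McOwen, Elliptic differential operators on noncompact manifolds, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 12 (1985).
\bibitem{LT} F. Luo and G. Tian, Liouville equation and spherical convex polytopes, Proc. Amer. Math. Soc. 116 (1992), 1119--1129.
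\bibitem{MM} B. McLeod and K. McLeod, The critical Sobolev exponent in two dimensions, Proc. Roy. Soc. Edinburgh Sect. A 109 (1988).
\bibitem{N1} D. Naimen, Infinite concentration and oscillation estimates for supercritical semilinear elliptic equations in discs. I, preprint (2025).
\bibitem{N2} D. Naimen, Infinite concentration and oscillation estimates for supercritical semilinear elliptic equations in discs. II, arXiv preprint (2025).
\bibitem{PT} J. Prajapat and G. Tarantello, On a class of elliptic problems in $\R^2$: symmetry and uniqueness results, Proc. Roy. Soc. Edinburgh Sect. A 131 (2001).
\bibitem{R} P. H. Rabinowitz, Some global results for nonlinear eigenvalue problems, J. Funct. Anal. 7 (1971).
\bibitem{SS} T. Senba and T. Suzuki, Chemotactic collapse in a parabolic-elliptic system of mathematical biology, Adv. Differential Equations 6 (2001).
\bibitem{Y} Y. Yomdin, The geometry of critical and near-critical values of differentiable mappings, Math. Ann. 264 (1983).
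\end{thebibliography}
\end{document}
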